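\documentclass[10pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}

\def\T{{\mathbb T}}
\def\P{\mathbf P}
\def\E{\mathbf E}
\def\FIID{\mathsf{FIID}}
\def\Aut{\mathrm{Aut}}
\def\cP{\mathcal P}
\def\cF{\mathcal F}
\def\dist{\mathrm{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Factors of i.i.d.\ on regular trees:\\ open local statistics and unattained optima}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a fully supported distribution on the labelings of a ball of $\T_d$ by a finite set comes from a factor of i.i.d.\ if and only if it is an interior point of the set of distributions that such factors can approximate. In that case it even comes from a factor of finite radius. We also show that, for every $d\geq 3$, no factor of i.i.d.\ independent set, cut or bisection is optimal among factors of i.i.d. In particular the local statistics of the Bernoulli graphing of $\T_d$ do not form closed sets, which solves a problem of Hatami, Lovász and Szegedy.
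\end{abstract}

\section{Introduction}

This paper settles a problem raised by Hatami, Lovász and Szegedy in their discussion of Bernoulli graphings in \cite{HLS}. It is about the local behavior of factor of i.i.d.\ processes ($\FIID$s) on the $d$-regular tree $\T_d$, where $d\geq 3$.

Let $V$ be the vertex set, $o\in V$ a root, $B(v,n)$ the ball of radius $n$ around $v$, and $B_n:=B(o,n)$. Throughout, $\Gamma$ is either $\Aut(\T_d)$ or a subgroup acting simply transitively on $V$, such as a free group acting on its Cayley graph. The label set $A$ is finite. An $\FIID$ is a process $X=\phi(\omega)\in A^V$, where $\phi$ is measurable and $\Gamma$-equivariant and the $\omega(v)$ are independent and uniform on $[0,1]$. It is a {\it block factor} of radius $R$ if $X(o)$ is a function of $\omega|_{B_R}$. It is {\it finitary} if almost surely there is an $R$ for which the conditional law of $X(o)$ given $\omega|_{B_R}$ is a point mass.

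Fix $r\geq 1$. The {\it statistic} $P_X$ of a $\Gamma$-invariant process $X$ is the law of $X|_{B_r}$. It is {\it positive} if it charges every labeling of $B_r$. Let $\cP$ be the set of statistics of invariant processes and $\cF\subset\cP$ the set of statistics of $\FIID$s. The closure $\overline{\cF}$ records what local algorithms can achieve with arbitrarily small error. Interiors will always be taken in the affine hull of $\cP$.

Hatami, Lovász and Szegedy asked whether the sets $\cF$ are closed (for $\Gamma=\Aut(\T_d)$ these are their sets $Q_{\mathcal G,r,|A|}$). They are not, and their positive part is in fact open:

\begin{theorem}\label{t.open}
For a positive $P\in\cP$ the following are equivalent.
\begin{enumerate}
\item[(i)] $P$ is the statistic of an $\FIID$.
\item[(ii)] $P$ is the statistic of a block factor.
\item[(iii)] $P$ is an interior point of $\overline{\cF}$.
\end{enumerate}
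\end{theorem}

So an infinite coding radius yields no new positive statistic, and no positive boundary point of $\overline\cF$ is realized. Such boundary points exist when $|A|\geq2$. Indeed, consider the segment from the statistic of uniform i.i.d.\ labels to that of a single uniform label shared by all vertices. It is positive except at its far end, and that end is outside $\overline\cF$ by the correlation bound of \cite{BSzV}.

The construction behind the theorem applies to the classical optimization problems, with no positivity assumption. Call an edge {\it cut} if its endpoints have different labels.

\begin{theorem}\label{t.examples}
Let $d\geq3$.
\begin{enumerate}
\item[(a)] For every $\FIID$ independent set there is one of larger density. If the given set is a block factor of radius $R$ and density $\alpha$, the density can be increased by $(1-2\alpha)/|B_{2R+4}|$.
\item[(b)] No $\{0,1\}$-valued $\FIID$ maximizes the expected number of cut edges at $o$, either among all such $\FIID$s or among those with fair marginals.
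\item[(c)] Among the $\FIID$s with a given marginal on $A$ other than a point mass, none minimizes the expected number of cut edges at $o$.
\item[(d)] The set $\cF$ is not closed for any $r\geq1$ and $|A|\geq2$.
\end{enumerate}
\end{theorem}

The last result says that an optimal $\FIID$ can exist only if the local patterns it uses already force its value. An {\it objective} is a function $h:A^{B_r}\to\mathbb R$ invariant under the stabilizer $\Gamma_o$. We write $P(h)$ for its mean under $P$.

\begin{theorem}\label{t.general}
Let $\Gamma=\Aut(\T_d)$, let $X$ be an $\FIID$ and let $h$ be an objective. Suppose that some $Q\in\cP$ has $\operatorname{supp}Q\subset\operatorname{supp}P_X$ and $Q(h)\neq P_X(h)$. Then there is an $\FIID$ $Y$ with $P_Y(h)>P_X(h)$. If $X$ is finitary, we can also require $\operatorname{supp}P_Y\subset\operatorname{supp}P_X$.
\end{theorem}

Much is known about the {\it value} of such problems. The supremum of the densities of $\FIID$ independent sets is asymptotic to $(\log d)/d$ \cite{RV}, and Csóka and Harangi \cite{CsH} recently separated it from the independence ratio of random regular graphs for all $d\geq18$. They work with optimizers in the weak closure of the $\FIID$s. By Theorem \ref{t.examples} these optimizers are never $\FIID$s.

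The closest earlier results on closedness concern laws on the whole tree. Harangi and Virág \cite{HV} found Gaussian weak limits of $\FIID$s that are not $\FIID$s, and Lyons \cite{Lyons} found $\{0,1\}$-valued ones. The spectral theorem of Backhausz and Virág \cite{BV} shows that no real-valued $\FIID$ attains the extremal correlation between neighbors. These results do not exclude that a limit with finitely many labels has the same statistic on $B_r$ as some other process which is an $\FIID$.

\begin{example}
The finiteness of $A$ matters. If an $\FIID$ on $\T_3$ has uniform marginals on $[0,1]$, then its clusters of equal labels are hyperfinite by \cite{CI}, so the expected number of uncut edges at $o$ is at most $2$ (see \cite{BLPS}). Answering a question of Gaboriau, Mester \cite{Mester} built such an $\FIID$ with all clusters infinite, and then this number equals $2$. Thus for the uniform marginal the minimum in Theorem \ref{t.examples}(c) is attained.
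\end{example}

We will use two standard facts without further comment. First, a uniform label can be split into infinitely many independent ones, so fresh randomness is always available at every vertex. Second, by martingale convergence an $\FIID$ $X$ has block factor approximations $X_R$ of radius $R$ with
\[
\epsilon_R:=\P\big(X(o)\neq X_R(o)\big)\longrightarrow0 .
\]
Hence statistics of block factors are dense in $\cF$, and far apart windows of $X$ are asymptotically independent. In particular an $\FIID$ cannot be almost surely a proper $2$-coloring, and it can be almost surely constant on $V$ only if it is deterministic.

\section{Centers, branches and patches}\label{s.patches}

We regard statistics as linear functionals on the finite dimensional space of objectives. Let $W$ be the linear span of the differences of elements of $\cP$. For a labeling $x$, let $h_v(x)$ be the value of $h$ on $x|_{B(v,r)}$, moved to $B_r$ by an element of $\Gamma$.

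Given $\rho\geq1$, let $S$ be the set of vertices whose fresh label is the largest within distance $2\rho$. We call its elements {\it centers}. The balls $B(c,\rho)$, $c\in S$, are disjoint, and $\delta:=\P(o\in S)=1/|B_{2\rho}|$. If $F$ is a bounded real process, jointly invariant with $S$, and $k\leq\rho$, then the Mass Transport Principle (Chapter 8 of \cite{LP}) gives
\begin{equation}\label{e.mtp}
\E\big[F(o);\ \dist(o,S)\leq k\big]=\delta\,\E\Big[\sum_{v\in B_k}F(v)\,\Big|\,o\in S\Big].
\end{equation}

Independent copies of any random object living on $B_\rho$ can be {\it placed} at the centers by a block factor. The center $c$ samples the object from a fresh label of its own. It then transports it by one of the finitely many maps $B_\rho\to B(c,\rho)$ induced by $\Gamma$, namely the one along which further fresh labels pull back to the lexicographically smallest vector. This map is uniformly distributed and its choice is equivariant.

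For a directed edge $e=(u,v)$, the {\it branch} $T_e$ is the component of $v$ after the edge is deleted, and the {\it overlap} is $O_e:=B(u,r)\cap B(v,r)$. Since we are in a tree,
\begin{equation}\label{e.overlap}
B(w,r)\subset T_e\cup O_e\ \text{ if } w\in T_e,\qquad B(w,r)\cap T_e\subset O_e\ \text{ if } w\notin T_e .
\end{equation}
Let $\partial_L$ be the set of directed edges leaving $B_L$. The branches $T_e$, $e\in\partial_L$, are the components of the complement of $B_L$.

\begin{definition}
A {\bf patch} of size $L\geq0$ for $X$ is a random labeling $\xi$ of $B_{L+2r}$, with $\Gamma_o$-invariant law, that has the same law as $X$ on $T_e\cap B_{L+2r}$ for each single $e\in\partial_L$. Its {\bf gain} is the functional
\[
G_\xi(h):=\sum_{v\in B_{L+r}}\big(\E h_v(\xi)-P_X(h)\big).
\]
\end{definition}

Thus a patch may couple the branches in any way and may put anything on $B_L$.

\begin{example}\label{x.patch}
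Let $r=1$ and $L=0$. Sample $b$ from the marginal of $X$ and give the label $b$ to all neighbors of $o$. Continue independently in each branch with the conditional law of $X$ given that label, and let $\xi(o)$ be any function of $b$. This is a patch.
\end{example}

\section{High Level Overview}

Suppose that $X$ is an $\FIID$ independent set of density $\alpha$, so that $\alpha<1/2$. The usual way to improve a process is to find finite configurations that can be changed profitably, as in \cite{Lyons,CsH}. But there is no reason for $X$ to contain one. We would like to create them: if we could install the patch of Example \ref{x.patch} with $\xi(o)=1-b$ at the centers, then a center would be occupied with probability $1-\alpha$ instead of $\alpha$.

The obvious attempt is to condition the source labels near the centers. This fails because $\phi$ is only defined almost everywhere, while the conditioned source is singular with respect to the i.i.d.\ one. Even for a block factor, the damage done at distant vertices could exceed the gain.

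Instead, each center prepares {\it several} versions of the source labels around itself, one for each branch, and a vertex reads the version meant for the branch it lies in. Each version alone is exactly i.i.d. So every vertex applies $\phi$ to an honest source, and away from the centers nothing changes in law. The versions are coupled with each other so that the outputs near a center form the patch with high probability. This is an analogue on the tree of cutting and rejoining edges of a random regular graph. It works because a ball that misses a center lies in a single branch.

Section \ref{s.main} carries this out. Section \ref{s.markov} supplies a large family of patches, and the last two sections show that their gains point in all the directions we need.

\section{The main construction}\label{s.main}

\begin{lemma}\label{l.main}
Let $X$ be an $\FIID$, let $\xi_1,\dots,\xi_m$ be patches of size $L$ for $X$, and let $\epsilon>0$. There are $\delta>0$ and $w_1,\dots,w_m\in W$ with $\|w_i-G_{\xi_i}\|<\epsilon$ such that
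\[
P_X+\delta\sum_i t_iw_i\in\cF\quad\text{for every probability vector }(t_1,\dots,t_m).
\]
\end{lemma}

\begin{proof}
Write $X=\phi(\omega)$, $B:=B_{L+2r}$ and $\rho:=L+2r+R$, where $R$ will be large. Consider the following random data on $B_\rho$. Choose an index $i$ with probability $t_i$, and sample $\xi$ from the law of $\xi_i$. For each $e\in\partial_L$ sample $\tilde\omega^e$ from the i.i.d.\ law conditioned on the event
\[
\phi(\tilde\omega^e)=\xi\ \text{ on }\ T_e\cap B ,
\]
which has positive probability. Call $\tilde\omega^e|_{B_\rho}$ the {\it version} for the branch $T_e$. By the definition of a patch, each $\tilde\omega^e$ is i.i.d.\ uniform given $i$.

Take centers $S$ for this $\rho$ and place independent copies of the data at them. Write $\xi^c$ for the labeling placed at $c$. Call $B(c,L)$ the {\it core} of $c$, and the components of its complement the branches of $c$. Let $\omega$ be an independent i.i.d.\ source. For a vertex $v$ in no core, define its {\it view} $\omega^v\in[0,1]^V$ as follows. On each ball $B(c,\rho)$, $c\in S$, it is the version for the branch of $c$ containing $v$. Outside these balls it is $\omega$. Set
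\[
Y(v):=\begin{cases}\xi^c(v)&\text{if $v$ is in the core of $c$,}\\ \phi(\omega^v)(v)&\text{if $v$ is in no core.}\end{cases}
\]
Given $S$, each view is i.i.d.\ uniform, since it uses one version from each center and different centers are independent. So $Y$ is almost surely well defined, and it is an $\FIID$. We compute its statistic.

Suppose first that $\dist(o,S)>L+r$. Then $B_r$ is connected and misses all cores, so it lies in one branch of each center. All its vertices therefore have the same view, and given $S$ the law of $Y|_{B_r}$ is exactly $P_X$.

Next condition on $S$, with $o\in S$, and on the index $i$ chosen at $o$. The ball $B$ lies in one branch of each other center. So the views from $B\setminus B_L$ agree outside $B_\rho$, where they are i.i.d.\ uniform and independent of the data at $o$. Consequently the conditional law $\nu_i$ of $Y|_B$ depends neither on $S$ nor on $t$. Put
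\[
w_i(h):=\sum_{v\in B_{L+r}}\big(\nu_i(h_v)-P_X(h)\big).
\]
Applying \eqref{e.mtp} with $F(v)=h_v(Y)-P_X(h)$ and $k=L+r$, we get
\[
P_Y=P_X+\delta\sum_it_iw_i .
\]
Taking $t$ to be a point mass shows that $w_i\in W$.

Finally, under the same conditioning let $v\in T_e\cap B$ with $e\in\partial_L$. The sources $\omega^v$ and $\tilde\omega^e$ are both i.i.d., and they agree on $B(v,R)\subset B_\rho$. Comparing each with the block approximation of radius $R$ shows that $Y(v)\neq\xi^o(v)$ has probability at most $2\epsilon_R$. Hence $\nu_i$ is within $2|B|\epsilon_R$ of the law of $\xi_i$ in total variation, and $w_i\to G_{\xi_i}$ as $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.examples}]
For (a)--(c) we take $r=1$ and the patch of Example \ref{x.patch}.

(a) The density satisfies $\alpha<1/2$, because at density $1/2$ the indicator $X$ of the set would be a proper $2$-coloring. Let $\xi(o)=1-b$ and
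\[
h(x):=x(o)-\frac12\sum_{u\sim o}x(o)x(u).
\]
Both $X$ and $\xi$ are independent sets, so $G_\xi(h)=1-2\alpha>0$. Lemma \ref{l.main} gives an $\FIID$ $Y$ with $P_Y(h)>\alpha$. From each edge with two occupied endpoints remove the endpoint with the smaller fresh label. What remains is an $\FIID$ independent set of density at least $P_Y(h)$. If $X$ has radius $R$, then $\epsilon_R=0$, so the construction with $\rho=R+2$ gives $P_Y(h)=\alpha+(1-2\alpha)/|B_{2R+4}|$.

(b) Let $h$ be half the number of cut edges at $o$, and let $\xi(o)=1-b$. Then $G_\xi(h)=d-2P_X(h)$, which is positive since $X$ is not a proper $2$-coloring. So the lemma gives $Y$ with $P_Y(h)>P_X(h)$. Given $S$, the label $Y(v)$ has the marginal of $X$ if $v\notin S$, and the law of $\xi(o)$ if $v\in S$. So fair marginals are preserved.

(c) Use the same $h$ with $\xi(o)=b$. Then $G_\xi(h)=-2P_X(h)<0$, and $Y$ has the same marginal as $X$.

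(d) Fix $a\in A$, and let the objective count the edges at $o$ with exactly one endpoint labeled $a$. If $\cF$ were closed it would be compact, so some $\FIID$ would maximize this objective. The indicator of its label $a$ would contradict (b).
\end{proof}

For finitary processes the error in Lemma \ref{l.main} can be removed.

\begin{lemma}\label{l.finitary}
If $X$ is finitary and $\xi$ is a patch for $X$, then $P_X+\delta'G_\xi\in\cF$ for some $\delta'>0$.
\end{lemma}

\begin{proof}
Keep the notation of the previous construction, let $\pi$ be the law of $X|_B$, and let $\ell$ be Lebesgue measure on $[0,1]^{B_\rho}$. For $y$ in the support of $\pi$, let $F_y$ be the set of values of $\omega|_{B_\rho}$ given which $X|_B=y$ almost surely. These sets are disjoint. Since $X$ is finitary, we can choose $\rho$ so that $\ell(F_y)\geq\pi(y)/2$ for all $y$. Then $\ell_1:=\sum_y\pi(y)\,\ell(\,\cdot\mid F_y)$ satisfies $\ell_1\leq2\ell$, so $\ell_0:=2\ell-\ell_1$ is a probability measure.

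We change the data so that each center is {\it active} or {\it idle}, with probability $1/2$ each. An active center samples $\xi$ and writes it on its core. For each branch it then samples $y$ from $\pi$ conditioned to agree with $\xi$ on that branch, and samples the version from $\ell(\,\cdot\mid F_y)$. This version has law $\ell_1$. An idle center samples one version from $\ell_0$ and shows it to all vertices. Its core vertices also form views and apply $\phi$ to them.

Given $S$, each version has law $(\ell_0+\ell_1)/2=\ell$, so the computation away from the centers is unchanged. At an active center $o$ we have $Y|_B=\xi$ almost surely. At an idle one $Y|_B$ has law $2\pi-\pi=\pi$, because both $\ell$ and $\ell_1$ produce the law $\pi$. By \eqref{e.mtp}, $P_Y=P_X+\frac\delta2G_\xi$.
\end{proof}

\section{Markov patches}\label{s.markov}

Fix an $\FIID$ $X$. Call a labeling of $B(v,r)$ {\it allowed} if $X$ takes it with positive probability. Let $\Omega_L$ be the set of labelings of $B_{L+r}$ that are allowed on $B(v,r)$ for every $v\in B_L$. Such a labeling need not occur in $X$. For a directed edge $e$ with stabilizer $\Gamma_e$, the {\it type} $\tau_e(x)$ is the $\Gamma_e$-orbit of $x|_{O_e}$. The next proof starts from the standard Markov extension of a neighborhood law, used for instance in \cite{BC}.

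\begin{lemma}\label{l.markov}
Let $\sigma$ be a signed measure on $\Omega_L$ whose image under $\tau_e$ is zero for every $e\in\partial_L$. Then there are $s>0$ and a patch $\xi$ of size $L$ such that, for every objective $h$,
\[
G_\xi(h)=s\sum_{x\in\Omega_L}\sigma(x)\sum_{v\in B_L}h_v(x).
\]
\end{lemma}

\begin{proof}
Sample the labels of $B_r$ from $P_X$. Then go through the vertices $v\in B_L\setminus\{o\}$ in order of distance from $o$. If $u$ is the parent of $v$, label $B(v,r)\setminus B(u,r)$ according to the conditional law of $X$ given the labels already present on $O_{(u,v)}$. Each vertex of $B_{L+r}$ is labeled exactly once. Call the resulting law $\mu$. By induction, $\mu$ agrees with the law of $X$ on each $B(v,r)$, $v\in B_L$. It charges every element of $\Omega_L$, since all the conditional probabilities involved are positive.

So $\mu+s\sigma$ is a probability measure for small $s>0$. Sample from it and apply a uniformly random element of $\Gamma_o$, obtaining $\zeta$. For $e\in\partial_L$ the type $\tau_e(\zeta)$ has the same law as $\tau_e(X)$. Note that $T_e\cap B_{L+r}\subset O_e\subset B_{L+r}$. Extend $\zeta$ independently to each $T_e$, $e\in\partial_L$, using the conditional law of $X$ given $X|_{O_e}=\zeta|_{O_e}$. The resulting labeling $\xi$ has a $\Gamma_o$-invariant law.

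Let $F$ be a bounded $\Gamma_e$-invariant function of the labels on $T_e\cup O_e$. The conditional mean of $F(X)$ given $X|_{O_e}$ depends only on $\tau_e(X)$, and therefore
\begin{equation}\label{e.samemean}
\E F(\xi)=\E F(X).
\end{equation}
Every element of $\Gamma_e$ acts on $T_e$ in the same way as some element of $\Gamma_o$. So the law of $\xi$ on $T_e\cap B_{L+2r}$ is $\Gamma_e$-invariant, and by \eqref{e.samemean} it equals that of $X$. Thus $\xi$, restricted to $B_{L+2r}$, is a patch.

By \eqref{e.overlap} we may apply \eqref{e.samemean} to $F=\sum_{w\in T_e\cap B_{L+r}}h_w$, so the branches contribute nothing to the gain. The vertices of $B_L$ contribute the stated amount, since $\mu(h_v)=P_X(h)$ for each of them.
\end{proof}

\section{Overwriting balls and the proof of Theorem \ref{t.open}}

If $x,x'\in A^{B_{2r}}$ differ only at $o$, define the functional
\[
D_{x,x'}(h):=\sum_{v\in B_r}\big(h_v(x')-h_v(x)\big).
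\]
We will need a second, much simpler construction. Take centers $S$ for some $\rho\geq2r$. Let $u$ be the uniform distribution on $A^{B_{2r}}$, and for small real coefficients $a=(a_{x,x'})$ consider the probability vector
\[
u_a:=u+\sum_{x,x'}a_{x,x'}\,(\mathbf 1_{x'}-\mathbf 1_x).
\]
Given an invariant process $Z$, independent of everything else, obtain $Z^a$ by overwriting the balls $B(c,2r)$, $c\in S$, with independent samples from $u_a$.

Away from $o$ the law $u_a$ is uniform. So the law of $Z^a$ on an $r$-ball containing no center does not depend on $a$, while an $r$-ball containing a center is entirely overwritten. By \eqref{e.mtp},
\begin{equation}\label{e.overwrite}
P_{Z^a}=\Psi_\rho(P_Z)+\delta\sum_{x,x'}a_{x,x'}D_{x,x'}.
\end{equation}
Here $\Psi_\rho$ is the linear map on laws on $A^{B_r}$ that resamples uniformly the labels within distance $2r$ of $S$. It maps $\cP$ into $\cP$, and it tends to the identity as $\rho\to\infty$.

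\begin{lemma}\label{l.span}
The functionals $D_{x,x'}$ span $W$.
\end{lemma}

\begin{proof}
They belong to $W$ by \eqref{e.overwrite}. It remains to show that if all of them vanish on $h$, then $P_Z(h)$ is the same for every invariant $Z$. Fix $a_0\in A$. Let $Z_p$ be obtained from $Z$ by replacing each label by $a_0$ independently with probability $p$. Let $Z_p^{v,1}$ and $Z_p^{v,0}$ be the same labeling with the replacement at $v$ forced and forbidden, respectively. Differentiating and then using mass transport,
\[
\frac{\mathrm d}{\mathrm dp}\,\E h_o(Z_p)=\sum_{v\in B_r}\E\big[h_o(Z_p^{v,1})-h_o(Z_p^{v,0})\big]=\sum_{v\in B_r}\E\big[h_v(Z_p^{o,1})-h_v(Z_p^{o,0})\big]=0 .
\]
Comparing $p=0$ and $p=1$, we see that $P_Z(h)$ is the value of $h$ on the constant labeling $a_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.open}]
Clearly (ii) implies (i).

Assume (i), say $P=P_X$. By positivity $\Omega_r=A^{B_{2r}}$. The root lies in no $O_e$ with $e\in\partial_r$, so Lemma \ref{l.markov} applies with $L=r$ and $\sigma=\mathbf 1_{x'}-\mathbf 1_x$. Hence a positive multiple of each $D_{x,x'}$ is the gain of a patch of size $r$. Since $D_{x',x}=-D_{x,x'}$, Lemma \ref{l.span} shows that the convex hull of these finitely many gains is a neighborhood of $0$ in $W$. This remains true when the gains are slightly perturbed inside $W$. By Lemma \ref{l.main}, $\cF$ contains a neighborhood of $P$, which gives (iii).

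Assume (iii). For large $\rho$ the map $\Psi_\rho$ is a bijection of the affine hull of $\cP$, and $\Psi_\rho^{-1}(P)$ is so close to $P$ that it lies in $\overline\cF$. Fix such a $\rho$. By Lemma \ref{l.span}, the last term of \eqref{e.overwrite} ranges over a neighborhood $U$ of $0$ in $W$, and $U$ does not depend on $Z$. Choose a block factor $Z$ with $P_Z$ so close to $\Psi_\rho^{-1}(P)$ that $P-\Psi_\rho(P_Z)\in U$. For a suitable $a$ the block factor $Z^a$ has statistic exactly $P$, which gives (ii).
\end{proof}

\section{Arbitrary supports and the proof of Theorem \ref{t.general}}

Without positivity, the allowed patterns may admit no finite modification at all; perfect matchings are an example. So we need the full strength of Lemma \ref{l.markov}. In this section $\Gamma=\Aut(\T_d)$, and $X,h,Q$ are as in Theorem \ref{t.general}.

Suppose that some patch from Lemma \ref{l.markov} has $G_\xi(h)\neq0$. Changing the sign of $\sigma$ if necessary, we may assume $G_\xi(h)>0$, and Lemma \ref{l.main} gives the required $Y$. If $X$ is finitary we use Lemma \ref{l.finitary} instead. The gain vanishes on objectives supported outside $\operatorname{supp}P_X$, so no new pattern appears. We may therefore assume that all these gains vanish on $h$, and we will derive the contradiction $Q(h)=P_X(h)$.

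Let $\Omega$ be the set of labelings of $V$ that are allowed on every $r$-ball. Both $X$ and any invariant process with statistic $Q$ lie in $\Omega$ almost surely. Let $E$ be the finite dimensional space of real functions on the types occurring in $\Omega$, where types at different directed edges are identified through $\Gamma$. For $f\in E$ we write $f(e)$ for the function $x\mapsto f(\tau_e(x))$ on $\Omega$, and $f(\partial_n):=\sum_{e\in\partial_n}f(e)$. Let $\lambda(f)$ be the mean of $f(e)$ under $Q$ minus its mean under $P_X$.

By assumption, $\sum_{v\in B_L}h_v$ is annihilated by every signed measure on $\Omega_L$ that annihilates all functions of a single type $\tau_e$, $e\in\partial_L$. So it is a sum of such functions. Averaging over $\Gamma_o$, which is transitive on $\partial_L$, we find $g_L\in E$ with
\begin{equation}\label{e.boundary}
\sum_{v\in B_L}h_v=g_L(\partial_L)\quad\text{on }\Omega,\qquad L\geq0 .
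\end{equation}
Define $q\in E$ by $q(e):=g_0(e)+g_0(\bar e)$, where $\bar e$ is the reversal of $e$. The case $L=0$ gives $Q(h)-P_X(h)=\frac d2\lambda(q)$, so our goal is $\lambda(q)=0$. Summing the case $L=0$ over the vertices of $B_L$ and comparing with \eqref{e.boundary}, we see that $f_L:=g_L-g_0$ satisfies
\begin{equation}\label{e.f}
f_L(\partial_L)=\sum_{j<L}q(\partial_j)\quad\text{on }\Omega .
\end{equation}
Take means and use $|\partial_j|=d(d-1)^j$. This gives $\lambda(f_L)=\lambda(q)\sum_{i=1}^L(d-1)^{-i}$, and so
\begin{equation}\label{e.lambda}
\lambda(f_{L+1}-f_L)=(d-1)^{-L-1}\lambda(q).
\end{equation}
We will show that the left side is zero for large $L$.

The {\it children} of $e=(u,v)$ are the edges $(v,w)$ with $w\neq u$. Let $E_1$ be the space of those $f\in E$ for which the sum of $f$ over the children of $e$ is, on $\Omega$, a function of $\tau_e$. Denote that function by $Mf\in E$. Put $E_0:=E$ and $E_{n+1}:=\{f\in E_1:Mf\in E_n\}$. These subspaces decrease, so from some point on they equal a subspace $E_\infty$, and $ME_\infty\subset E_\infty$.

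\begin{lemma}\label{l.deep}
The functional $\lambda$ vanishes on $E_\infty$.
\end{lemma}

\begin{proof}
Let $f\in E_\infty$. Then $(d-1)^{-n}(M^nf)(e)$ is the average of $f$ over the $n$th generation of descendants of $e$. Under $X$ this average tends in $L^2$ to the mean of $f$, since distant windows of $X$ are asymptotically independent. There are finitely many types and each has positive probability under $X$. So $(d-1)^{-n}M^nf$ tends to a constant in $E$, and its image under $\lambda$ tends to $0$. But this image equals $\lambda(f)$ for every $n$.
\end{proof}

\begin{lemma}\label{l.descent}
Let $f\in E$ and $n\geq1$. If $f(\partial_n)$ depends, on $\Omega$, only on the labels in $B_{n-1+r}$, then $f\in E_1$ and $f(\partial_n)=(Mf)(\partial_{n-1})$. If $f(\partial_n)$ vanishes on $\Omega$, then $f\in E_n$.
\end{lemma}

\begin{proof}
Let $e\in\partial_{n-1}$, and let $x,x'\in\Omega$ agree on $O_e$. Let $y$ equal $x'$ on $T_e$ and $x$ elsewhere. By \eqref{e.overlap}, $y$ agrees with $x'$ on the $r$-balls centered in $T_e$, and with $x$ on all other $r$-balls. In particular $y\in\Omega$, and $y=x$ on $B_{n-1+r}$. So $f(\partial_n)$ takes the same value at $y$ and at $x$. The terms belonging to edges other than the children of $e$ are also the same at $y$ and at $x$. Hence the sum over the children of $e$ is the same at $x'$ and at $x$. This sum is therefore determined by the labels on $O_e$, and being $\Gamma_e$-invariant, it is determined by $\tau_e$. This proves the first claim, and the second follows by induction on $n$.
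\end{proof}

The right side of \eqref{e.f} depends only on the labels in $B_{L-1+r}$. By Lemma \ref{l.descent}, $f_L\in E_1$ for $L\geq1$, and
\[
k_L:=Mf_L-f_{L-1}-q
\]
satisfies $k_L(\partial_{L-1})=0$ on $\Omega$. Thus $k_L\in E_{L-1}$. Now put $\Delta_L:=f_{L+1}-f_L$. For $L\geq1$ we have $\Delta_L\in E_1$ and
\[
M\Delta_L=\Delta_{L-1}+k_{L+1}-k_L .
\]
Starting from $\Delta_0\in E_0$, induction gives $\Delta_L\in E_L$ for all $L$. So $\Delta_L\in E_\infty$ for large $L$, and Lemma \ref{l.deep} together with \eqref{e.lambda} yields $\lambda(q)=0$. This proves Theorem \ref{t.general}. \qed

\begin{remark}
We do not know whether the last sentence of Theorem \ref{t.general} holds for all $\FIID$s. Lemma \ref{l.main} may create forbidden patterns, though at a density negligible compared with the gain. For independent sets this was harmless because each violation could be removed at bounded cost.
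\end{remark}

\end{document}
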